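\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\para}[1]{\par\medskip\noindent\refstepcounter{thm}{\bf(\thethm) #1.}\ }
\newcommand{\pf}{\par\noindent Proof: }
\newcommand{\step}[2]{\par\smallskip\noindent\underline{Step #1} {\bf(#2):}\ }
\newcommand{\OO}{\mathcal O}
\newcommand{\JJ}{\mathcal J}
\newcommand{\St}{\mathcal S}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
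\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\disc}{disc}

\title{The weighted Fundamental Lemma for stable twisted Endoscopy\\ of Classical Groups in odd residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$. For $p$-adic $F$ and $p\ne2$, Ballmann, Weissauer and Weselmann \cite{BWW} study the stable lifts
\[
\begin{array}{ll}
H&\tilde G\\ \hline
\Sp_{2n}&\PGL_{2n+1}\rtimes\langle\Theta\rangle\\
\mathrm{GSpin}_{2n+1}\qquad&(\GL_{2n}\times\GL_1)\rtimes\langle\Theta\rangle\\
\Sp_{2n}&\SO_{2n+2}\rtimes\langle\Theta\rangle .
\end{array}
\]
Their main result (Theorems 6.7, 7.11 and 8.8 there) derives the three fundamental lemmas for the unit element from a conjecture $(BC_n)$. It says that regular topologically unipotent elements of $\SO_{2n+1}(F)$ and $\Sp_{2n}(F)$ with the same eigenvalues, apart from the extra eigenvalue $1$, have the same stable orbital integrals.

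This conjecture is a case of Waldspurger's non-standard fundamental lemma \cite{W1}, proved by Ng\^o \cite{N} for large $p$. In characteristic zero the twisted fundamental lemma is now known for every $p$ \cite{LMW,LW}. For function fields of small characteristic, Bartling and Ito \cite{BI} obtain the standard and base change lemmas and propose the twisted case as a further application.

The trace formula needs the \emph{weighted} versions of these identities \cite{A3,W2}. Extending work of Chaudouard and Laumon \cite{CL}, Halleck-Dub\'e \cite{HD} has recently proved the weighted lemma for Lie algebras and its non-standard variant, and with them the twisted weighted lemma. That route uses the Hitchin fibration and the reductions of \cite{W2}, and it requires $p$ to be large with respect to the group. We remove this restriction for the lifts above.

\begin{thmA}
Let $F$ be any non-archimedean local field with $p\neq2$. Let $\mathbf M_B\subset\SO_{2n+1}$ and $\mathbf M_C\subset \Sp_{2n}$ be Levi subgroups with the same blocks $\GL_{n_1}\times\dots\times\GL_{n_k}$, and put $n_0=n-\sum n_i$. Let $x_B,x_C$ be elements of their Lie algebras, regular semisimple in $\mathfrak{so}_{2n+1}$ and $\mathfrak{sp}_{2n}$, with the same nonzero eigenvalues in each block. Then Arthur's stabilized weighted orbital integrals of the unit functions satisfy
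\[
s^{\Sp_{2n}}_{\mathbf M_C}(x_C)=c\cdot s^{\SO_{2n+1}}_{\mathbf M_B}(x_B),\qquad c=1\text{ if }n_0>0,\quad c=\tfrac12\text{ if }n_0=0 .
\]
\end{thmA}

\begin{thmB}
Over the same fields, the fundamental lemmas for the three lifts hold in weighted form, for every Levi subgroup and every strongly regular element.
\end{thmB}

The precise statements are Theorems \ref{thm:BC} and \ref{thm:twisted}. For $k=0$ they give $(BC_n)$ and the three lemmas of \cite{BWW} for strongly regular elements, now including function fields of small odd characteristic. The hypothesis on $p$ in Theorem A cannot be weakened, since $(BC_1)$ is false for $p=2$; see (\ref{p=2}). We prove nothing about the twisted groups for $p=2$, and we treat only the stable endoscopic datum of each Levi subgroup.

The proofs are local and use no earlier fundamental lemma. We count self-dual lattices containing a given vector, and show that this number is a signed sum over ideals of $\OO[X]$ (Theorem \ref{thm:count}). When the vector becomes small, the count determines the weighted orbital integrals, while the signed sum factors into two zeta functions. Types $B$, $C$ and $D$ are built from the same factors, which gives Theorem A.

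Several ideas are borrowed. Induction combined with an uncertainty principle is Beuzart-Plessis' method for the Jacquet--Rallis lemma \cite{BP}. Recovering endoscopic identities from small vectors is due to Xiao \cite{X} in the unweighted unitary case. Zeta functions counting ideals were related to orbital integrals by Yun \cite{Y}, and our signs come from the description of the tame symbol in \cite{ADK}. Mao and Wan \cite{MW} have recently proved a relative fundamental lemma for orthogonal groups by an induction that alternates between even and odd sizes, as ours does. The orthogonal half of Theorem \ref{thm:count} appears to be close to their Lie algebra identities. We have not compared the statements in detail and claim no priority for that half.

\section{Weighted orbital integrals}

\para{Notations}
$F$ has ring of integers $\OO$, uniformizer $\varpi$ and residue field of odd order $q$. Let $\chi$ be the quadratic character of the residue field, extended to $F^\times$ by $\chi(\varpi)=1$, and put $\iota=\chi(-1)$. Fix a character $\psi$ of $F$ that is trivial on $\OO$ but not on $\varpi^{-1}\OO$. Put $\rho=q^{-1/2}\sum_{y\bmod\varpi}\psi(y^2/\varpi)$, so that $\rho^2=\iota$. On an \'etale $F$-algebra, $|t|$ is the absolute value of the norm. We write $\ell(M)$ for the length of a module.

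\para{Lie algebras}\label{lie}
Let $f\in F[X]$ be monic and separable with $f(0)\ne0$, and let $E=F[X]/(f)$. Put $V=F[x]/(f(x^2))$ for $G=C,D$ and $V=F[x]/(xf(x^2))$ for $G=B$, with the involution $\bar x=-x$. A \emph{form} on $V$ is a nondegenerate bilinear form for which $x$ is skew, alternating for $C$ and symmetric for $B$ and $D$. For $B$ we prescribe a unit discriminant; by rescaling, it does not matter which. Forms are taken modulo $V^\times$, and lattices in $V$ are always $x$-stable. The Weyl discriminants are $|\Delta_D|=|\disc f|$ and $|\Delta_B|=|\Delta_C|=|f(0)\disc f|$.

A \emph{Levi datum} is a factorization $f=f_0f_1\cdots f_k$ with a square root $x_i$ of $X$ in $E_i=F[X]/(f_i)$ for each $i\ge1$. It gives $V=V_0\oplus\bigoplus_i(V_i^+\oplus V_i^-)$, where $x$ acts on $V_i^\pm=E_i$ by $\pm x_i$. The datum is \emph{elliptic} if $E_1,\dots,E_k$ are fields and $X$ is a square in no factor of $E_0$.

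For a subset of $\{1,\dots,k\}$ with signs $\sigma$, put $V_\sigma=\bigoplus V_i^{\sigma_i}$. A self-dual lattice $L$ gives the lattice $L_\sigma=L\cap V_\sigma$ and the self-dual lattice $L^\sigma=(L\cap V_\sigma^\perp)/L_\sigma$. Fix dual Haar measures on $V_i^+$ and $V_i^-$. A choice $P$ of $\sigma\in\{\pm\}^k$ and of an ordering of the indices gives a flag in $V_\sigma$. Define $H_P(L)\in\mathbb R^k$ by letting $\sigma_iH_P(L)_i$ be $\log_q$ of the volume of the graded piece of $L$ in $V_i^{\sigma_i}$. Arthur's weight $w(L)$ is the volume of the convex hull of these points. By \cite[\S6]{A1},
\begin{equation}\label{arthur}
(-1)^kw(L)=\lim_{\lambda\to0}\sum_Pe^{\lambda\cdot H_P(L)}/\theta_P(\lambda),\qquad
\theta_P=(\mu_1-\mu_2)\cdots(\mu_{k-1}-\mu_k)\mu_k ,
\end{equation}
where $\mu_1,\dots,\mu_k$ are the $\sigma_i\lambda_i$ in the chosen order.

Let $\Lambda\subset V^\times$ be generated by one element $(\varpi_i,\varpi_i^{-1})$, with $\varpi_i$ a uniformizer, for each factor field of $E$ in which $X$ is a square. There are finitely many self-dual lattices modulo $\Lambda$. For $S\subset\{1,\dots,k\}$, apply all this to $f_0f_S$, where $f_S=\prod_{i\in S}f_i$, and put
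\begin{equation}\label{defJ}
\JJ_G(f_0;S)=|\Delta_G|^{1/2}\sum_{\text{forms}}\ \sum_{L\text{ self-dual}\bmod\Lambda}w(L).
\end{equation}
For $B$ and $C$, and for $D$ with $f_0=1$, this is the normalized weighted orbital integral of the unit function, summed over the stable class in the Levi subgroup. The hyperspecial subgroup and the centralizer modulo $\Lambda$ have volume $1$. For $S=\emptyset$ it is the normalized stable orbital integral.

\para{Groups}\label{groups}
Let $f(u)$ now be a monic separable reciprocal polynomial of degree $2n$ with $f(\pm1)\neq0$. Put $\mathcal E=F[u]/(f)$, with $\bar u=u^{-1}$. We use six families of spaces and nondegenerate bilinear forms $h$:
\[
\begin{array}{l|l|l|c}
G&V&\text{forms}&(G_+,G_-)\\ \hline
\Sp&\mathcal E&\text{alternating, $u$-invariant}&(C,C)\\
\SO_\od&\mathcal E\oplus F_+&\text{symmetric, $u$-invariant}&(B,D)\\
\SO_\ev&\mathcal E&\text{symmetric, $u$-invariant}&(D,D)\\
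\widetilde\PGL&\mathcal E\oplus F_+&h(y,z)=h(uz,y)&(B,C)\\
\widetilde\GL&\mathcal E&h(y,z)=-h(uz,y)&(C,D)\\
\widetilde\SO&\mathcal E\oplus F_+\oplus F_-&\text{symmetric, $u$-invariant}&(B,B)
\end{array}
\]
Here $u=\pm1$ on the line $F_\pm$. Whenever such a line occurs, a unit discriminant is prescribed. The last three rows describe the strongly regular classes in the non-neutral components of twisted $\PGL_{2n+1}$, $\GL_{2n}$ and $\SO_{2n+2}$. Elements match in the sense of \cite{BWW} when they have the same $f$.

A Levi datum consists of factors $f_i$, $i\geq1$, each written as a polynomial times its reciprocal. Lattices are $u$-stable, and self-dual means that $h$ is unimodular. We define $\JJ_G(f_0;S)$ by (\ref{defJ}). For $\widetilde\SO$ we insert a factor $\frac12$, which accounts for the two components of the centralizer as in \cite[5.1]{BWW}. For compact elements, $|\Delta_G|$ is $|\Delta_{\SO_\ev}|$ multiplied by $|f(\pm1)|$ for each sign with $G_\pm\ne D$.

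The integrals for $\widetilde\GL_{2n}\times\GL_1$ and $\mathrm{GSpin}_{2n+1}$ vanish unless the multiplier is a unit. In that case they equal those for $\widetilde\GL$ and $\SO_\od$, so we need not mention them again.

\para{Stabilization}\label{stab}
Functions on the subsets of $\{1,\dots,k\}$ form a commutative algebra under $(A*A')(S)=\sum_{U\subset S}A(U)A'(S\setminus U)$. A function with $A(\emptyset)=1$ is invertible and has a unique square root of the same kind. Define functions $\St$, with $\St(1;\emptyset)=1$, by
\begin{equation}\label{defS}
\JJ_B(f_0)=\St_B(f_0)*\St_B(1),\qquad \JJ_C(f_0)=\St_C(f_0)*\St_D(1),\qquad \JJ_D(1)=\St_D(1)*\St_D(1).
\end{equation}
For groups use the same formulas with $\SO_\od,\Sp,\SO_\ev$ in place of $B,C,D$.

This is Arthur's recursion \cite[\S5]{A3}, which reads
\[
s^G_{\mathbf M}=\JJ_G-\sum_{s\ne1}[Z(\hat G_s):Z(\hat G)]^{-1}s^{G_s}_{\mathbf M}.
\]
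Indeed, the elliptic $s\in Z(\hat{\mathbf M})/Z(\hat G)$ attach a sign to each block. The groups $G_s$ are of type $B\times B$, $C\times D$ or $D\times D$, and the index is always $2$. For orthogonal $G$ with $f_0=1$ the signs count only up to a common sign. A factor $\SO_2$ is not elliptic, and correspondingly its $\JJ_D$ is zero. Hence $s^G_{\mathbf M}=\St_G(f_0;S)$, except that $s^G_{\mathbf M}=2\St_G(1;S)$ for orthogonal $G$ with $f_0=1$ and $S\ne\emptyset$.

\para{Parabolic descent}\label{parab}
We use the Iwasawa decomposition in the following standard form. The map $L\mapsto(L_\sigma,L^\sigma)$ is onto all pairs consisting of a stable lattice and a stable self-dual lattice. Each fiber has $|\Delta_G|^{-1/2}|\Delta_{\mathbf L}|^{1/2}$ elements, where $\mathbf L$ is the Levi subgroup attached to $\sigma$. The same holds for flags.

\begin{lemma}\label{descent}
Let $G_1,\dots,G_4$ be four of the families in (\ref{lie}), or four of those in (\ref{groups}). If
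$\JJ_{G_1}(f_0)*\JJ_{G_2}(1)=\JJ_{G_3}(f_0)*\JJ_{G_4}(1)$
holds for all elliptic data, it holds for all Levi data.
\end{lemma}
\pf For $0\le j\le k$, let $I_j$ index the split pairs of fields in the $j$-th factor, and let $f_{00}$ be the remaining factor of $f_0$. This is an elliptic datum with blocks $I=\bigcup I_j$. The original polytope is the image of the new one under $y\mapsto(\sum_{i\in I_j}y_i)_{j\ge1}$.

A \emph{flat} $\LL$ consists of a subset $S'\subset I$ and a partition of $I\setminus S'$ into signed parts, each taken up to a common sign. The corresponding faces are parallel to $\mathbb R^{S'}\oplus\bigoplus_{\text{parts}}\{\sum\sigma_iy_i=0\}$. Let $D(\LL)$ be the Jacobian of the projection on this space, or $0$ if the projection is not bijective there. By Arthur's descent formula \cite[\S7]{A2}, the volume of the image is the sum over $\LL$ of $D(\LL)$ times the volume of one such face, chosen independently of the lattice. By (\ref{parab}),
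\[
\JJ_G(f_0;\{1,\dots,k\})=\sum_\LL D(\LL)\,j(\LL)\,\JJ_G(f_{00};S').
\]
Here $j(\LL)$ is the product of the weighted integrals on the general linear groups of the parts. It does not depend on $G$.

Insert this in a convolution. Join two vertices of $\{0,\dots,k\}$ if some part of $\LL$ meets both of their sets $I_j$. The pairs of flats with union $\LL$ arise by distributing the connected components between the two factors, the component of $0$ going to the first.

Suppose $D(\LL)\neq0$. A component with $m$ nonzero vertices must contribute dimension $m$. By connectedness its parts contribute at least $m-1$, and at least $m$ if it contains $0$. So it contains at most one element of $S'$, and none if it contains $0$. Every splitting of $S'$ therefore occurs $2^{c(\LL)}$ times, where $c(\LL)$ counts the components containing neither $0$ nor an element of $S'$. The convolution equals
$\sum_\LL2^{c(\LL)}D(\LL)j(\LL)\,(\JJ_{G_1}(f_{00})*\JJ_{G_2}(1))(S')$, and the claim follows.\qed

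\section{Oriented modules}

\para{Orientations}
Let $M$ be an $\OO$-module of length $r$. A \emph{frame} is a sequence $m_1,\dots,m_r$ whose first $j$ members generate a submodule of length $j$, for each $j$. Frames give generators of the determinant line of $M$ over the residue field \cite{St}. An \emph{orientation} is a generator modulo squares. There are two, $\pm[M]$, and those of the zero module are $\pm1$. We use the following rules.
\begin{itemize}
\item An exact sequence $0\to M'\to M\to M''\to0$ gives an associative product $[M'][M'']$, by concatenating frames. Exchanging two adjacent factors that form a direct sum multiplies it by $\iota^{\ell(M')\ell(M'')}$.
\item A cyclic subquotient generated by $v$ has the orientation $[v]$ of the frame $(\dots,\varpi v,v)$. For a unit $u$ we have $[uv]=\chi(u)^{\ell}[v]$, where $\ell$ is the length. If $M$ is oriented, we orient $M/\OO v$ by $[M]=[v][M/\OO v]$.
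\item The dual $M^*=\Hom(M,F/\OO)$ has the orientation $[M]^*$ of a frame $(m_r^*,\dots,m_1^*)$ with $\langle m_i,m_j^*\rangle=0$ for $i<j$ and $\langle m_i,m_i^*\rangle=\varpi^{-1}$. Then $([M'][M''])^*=[M'']^*[M']^*$. For a cyclic module, $[v]^*=[v^*]$ if $\langle v,v^*\rangle=\varpi^{-\ell}$.
\end{itemize}
An automorphism of $\bigoplus_j(\OO/\varpi^j)^{m_j}$ with diagonal blocks $g_j$ multiplies the orientation by $\prod\chi(\det g_j)^j$. Call $M$ \emph{even} if its elementary divisors $\lambda_1\ge\lambda_2\ge\cdots$ are all even. Then the product of the $[e_i]$ over a basis is a canonical orientation, compatible with duality. Every other module has an automorphism reversing the orientation. For oriented $M$ put
\[
e(M)=\begin{cases}\pm q^{\frac12\sum i\lambda_i}&M\text{ even},\\0&\text{otherwise},\end{cases}
\qquad\qquad\eps_M(v)=e(M/\OO v),
\]
with the sign $+$ exactly when the orientation is canonical.

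\begin{lemma}\label{two}
Let $\OO v_1\cap\OO v_2$ have length $\ell_0$ and generator $\varpi^{s_1}v_1=u\varpi^{s_2}v_2$, where $u$ is a unit and $s_i=\ell(\OO v_i)-\ell_0$. On $\OO v_1+\OO v_2$ we have $[v_1][v_2]=\chi(u)^{\ell_0}\iota^{s_1s_2}[v_2][v_1]$.
\end{lemma}
\pf Each side consists of the intersection followed by the two cyclic summands of the quotient. The generators of the intersection differ by $u$, and the summands are exchanged.\qed

\begin{prop}\label{fourier}
If $M$ is oriented of length $r$ and $M^*$ has the dual orientation, then
\[
q^{-r/2}\sum_{v\in M}\eps_M(v)\,\psi(\langle v,v^*\rangle)=\rho^{r^2}\eps_{M^*}(v^*).
\]
\end{prop}
\pf Write $M=\bigoplus_{i=1}^nM_i$ with $M_i=(\OO/\varpi^{\lambda_i})^{m_i}$ and $\lambda_1>\dots>\lambda_n>\lambda_{n+1}=0$. Orient it by the standard basis.

\step1{The values of $\eps_M$}
Call a sequence $a$ with $a_{n+1}=0$ admissible if $t_i=a_i-a_{i+1}$ lies in $[0,\lambda_i-\lambda_{i+1}]$ for all $i$. Let $\nu_i\le\lambda_i$ be the valuation of the component $v_i$ of $v$. The largest admissible $a\le\nu$ is $a_i=\min_j(\nu_j+\max(0,\lambda_i-\lambda_j))$. It is characterized by $\nu\ge a$, with equality at each $i$ where $a_i$ alone can be raised admissibly.

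Unipotent automorphisms and automorphisms of the $M_i$ bring $v$ to $\sum\varpi^{a_i}u_ie_i$, with units $u_i$ and basis vectors $e_i\in M_i$. The other basis vectors split off from $M/\OO v$, and the remaining elementary divisors are $\lambda_{i+1}+t_i$. So $M/\OO v$ is even exactly when all $t_i\equiv\lambda_{i+1}\pmod2$ and $m_i=1$ for odd $\lambda_i$. If the last condition fails, both sides of the proposition vanish; we assume that it holds.

Suppose $M/\OO v$ is even. For odd $\lambda_i$ the parities allow $a_i$ to be raised, so $\nu_i=a_i$ and no automorphism of $M_i$ was needed. We claim that
\[
\eps_M(v)=C\,q^{\frac12\sum m_ia_i}\prod_{\lambda_i\text{ odd}}\chi(v_i),
\]
where $C>0$ depends only on the isomorphism class of $M$. The absolute value follows from the elementary divisors. For the sign, discard the other basis vectors and rescale the $e_i$ to make all $u_i=1$. Lemma \ref{two} gives $[v][e_1]=[e_1][v]$, because $s_2=\lambda_2+t_1$ is even. Since $e_1$ has maximal order in $M/\OO v$, it generates a direct summand. Now divide by $e_1$ and use induction.

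\step2{Expansion in product functions}
Expand the equalities $\nu_i=a_i$ for even $\lambda_i$ by inclusion and exclusion. This gives $\eps_M(v)=C\sum_{(a,c)}\prod_i\phi_i(v_i)$. Here $c_i=1$ for odd $\lambda_i$, $c_i\in\{0,2\}$ for even $\lambda_i$, and $c_{n+1}=0$. The sum is over
\begin{equation}\label{range}
c_{i+1}\le t_i\le\lambda_i-\lambda_{i+1}-c_i,\qquad t_i\equiv\lambda_{i+1}\pmod2,
\end{equation}
and $q^{-m_ia_i/2}\phi_i$ is
\[
1_{\nu_i\ge a_i}\quad(c_i=0),\qquad \chi(v_i)1_{\nu_i=a_i}\quad(c_i=1),\qquad-1_{\nu_i\ge a_i+1}\quad(c_i=2).
\]
The unitary Fourier transform on $M_i$ replaces $a_i$ by $\lambda_i-c_i-a_i$ in $\phi_i$, with a factor $\rho$ when $c_i=1$. This substitution reflects each interval in (\ref{range}) and preserves the parities.

So the transform of $\eps_M$ is $\rho^m\eps_{M^*}$, where $m$ is the number of odd $\lambda_i$ and $M^*$ is oriented by the dual basis in the same order. That orientation is $\iota^{m(m-1)/2}[M]^*$. Finally $\rho^m\iota^{m(m-1)/2}=\rho^{m^2}=\rho^{r^2}$.\qed

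\begin{lemma}\label{ext}
Let $M'$ and $M''$ be oriented, and orient each extension $M$ of $M''$ by $M'$ by $[M'][M'']$. The mean of $e(M)$ over $\Ext^1(M'',M')$ is $e(M')e(M'')$.
\end{lemma}
\pf If one of the modules is not even, an automorphism reversing its orientation shows that the mean is zero. Assume both are even.

First let $M''=\OO/\varpi^j$. Take $m$ large and even, and put $Z=\OO/\varpi^m$ and $P=M'\oplus Z$. The extensions are the modules $P/\OO(v,\varpi^j)$ with $v\in M'$. For $z^*\in Z^*$ of large valuation, $\eps_{P^*}(0,z^*)=|M'|^{1/2}e(M')\eps_{Z^*}(z^*)$. Applying Proposition \ref{fourier} to $P$ and to $Z$ gives, for $i=j$ and $i=j+1$,
\[
\sum_{M'\oplus\varpi^iZ}\eps_P=|M'|\,e(M')\sum_{\varpi^iZ}\eps_Z .
\]
Subtract the two identities. Both functions are invariant under units acting on $Z$, so the claim follows.

In general we use induction on $\ell(M'')$, and for fixed length on the order of $\mathrm{End}(M'')$. Write $M''=M_1\oplus M_2$ with nonzero summands. Consider block triangular presentation matrices whose diagonal blocks present $M',M_1,M_2$. By induction on the length, the mean of $e$ over them is $e(M')e(M_1)e(M_2)$. For the same reason this is the mean of $e(M')e(M''_\xi)$ over the extensions $M''_\xi$ of $M_2$ by $M_1$. So the asserted identity holds on average over $\xi$. It holds for each $\xi\ne0$, since a non-split extension has fewer endomorphisms. Hence it holds for $\xi=0$.\qed

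\section{Lattices and ideals}

\para{Orienting $L/XL$}
Put $R=\OO[X]$. Let $f\in R$ be monic and separable of degree $n$, with $f(0)\ne0$. Put $r=\val f(0)$ and $R_f=R/(f)\subset E$. Let $\res(y)=\Tr(y/f'(X))$, which is the coefficient of $X^{n-1}$. Lattices in $E$ are $X$-stable, and $L^\vee$ is the dual of $L$ for $\res(yz)$. We have $R_f^\vee=R_f$, and we take $\vol R_f=1$. Let $\eta(t)$ be the product of the Hilbert symbols $(X,t)$ over the factors of $E$. Then $\eta(X)=\eta(-1)=\iota^r$.

The module $M_L=L/XL$ has length $r$. Orient $M_{R_f}=\OO/f(0)$ by $[1]$. For $L_1\subset L_2$ require, on $L_2/XL_1$, that
\begin{equation}\label{transport}
[M_{L_1}][L_2/L_1]=\iota^{r\ell(L_2/L_1)}[XL_2/XL_1][M_{L_2}],
\end{equation}
where the orientations of $L_2/L_1$ and $XL_2/XL_1$ correspond under $X$. This rule is transitive, so it orients every $M_L$.

\begin{lemma}\label{orient}
\begin{itemize}
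\item[(a)] Let $E=E'\times E''$, $L'=L\cap E'$ and $L''=L/L'$. Then $[M_L]=\pm[M_{L'}][M_{L''}]$ with a sign independent of $L$. The sign is $+$ if $X$ is a square in $E'$ or in $E''$.
\item[(b)] Multiplication by $t\in E^\times$ carries $[M_L]$ to $\eta(t)[M_{tL}]$.
\item[(c)] The pairing $\res(yz/X)$ identifies $M_{L^\vee}$ with $M_L^*$, and $[M_L]^*=\chi(-f(0))^r[M_{L^\vee}]$.
\end{itemize}
\end{lemma}
\pf Decompose both sides of (\ref{transport}) along $E'$ and $E''$. Two exchanges give the factor $\iota^{r'\ell''+r''\ell'}$. So the product orientations also satisfy (\ref{transport}), which proves the first part of (a).

The sign in (b) is independent of $L$ and multiplicative in $t$. By (a) we may assume that $E$ is a field, and we take $L=\OO_E$. Let $\chi_E$ be the quadratic character of its residue field. A unit $t$ gives $\chi_E(t)^m$, where $m$ is the valuation of $X$. For a uniformizer $t$ with $X=ut^m$, formula (\ref{transport}) gives $\chi_E((-1)^mu)$. These are the values of $(X,t)$.

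To finish (a), let $X$ be a square in $E'$. Then $r'$ is even and $\eta'=1$. Let $f_1,f_2$ be the factors of $f$ belonging to $E',E''$. For $L=R_f$ we have $L'=f_2R_{f_1}$ and $L''=R_{f_2}$, and the sign is $+$ by (b). The order of $E'$ and $E''$ is irrelevant, as one sees on a direct sum of lattices.

Dualizing (\ref{transport}) gives the same rule for $L_2^\vee\subset L_1^\vee$. So it suffices to check (c) for $R_f$, where $\res(1/X)\equiv-1/f(0)$ modulo $\OO$.\qed

\para{The functions $\Phi^{ab}$}
Let $a,b\in\{0,1\}$, let $v\in E$, and let $v^*$ be a linear form on $E$. We identify $g\in E$ with the form $\res(g\,\cdot)$. If $v\in L$ and $v^*(L)\subset\OO$, then $v$ gives an element of $M_L$, and $y\mapsto v^*(y/X)$ gives one of $M_L^*$. If also $av\in\ker(bv^*)$, put
\[
\Phi_L^{ab}(v,v^*)=e(Q),\qquad Q=\ker(bv^*)/\OO av,\qquad[M_L]=[av][Q][bv^*]^*.
\]
In all other cases put $\Phi^{ab}_L(v,v^*)=0$. Lemma \ref{orient} gives
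\begin{equation}\label{sym}
\Phi^{ab}_{tL}(tv,t^{-1}v^*)=\eta(t)\Phi_L^{ab}(v,v^*),\qquad
\Phi_L^{ab}(v,v^*)=\chi(-f(0))^r\,\Phi^{ba}_{L^\vee}(v^*,v).
\end{equation}
We write $\eps_L(v)$ for $\eps_{M_L}(v)$, extended by zero outside $L$.

\para{Weights of ideals}
Let $I\subset R$ be an ideal of finite index. Put $A=R/I$ and $K=I/XI$. Evaluation at $0$ maps $K$ onto $\varpi^s\OO$, where $s=\ell(A/XA)$. Its kernel $T\cong\ker(X|A)$ has length $s$. Orient $T$ by the following identity on $A$, in which the orientations of $A/T$ and $XA$ correspond under $X$:
\[
[T][A/T]=\iota^{s(\ell(A)+1)}[XA][1].
\]
For $h\in I$ with $h(0)\ne0$, the module $K/\OO h$ is an extension of $\varpi^s\OO/h(0)\OO$ by $T$. Orient it by $\iota^{s\val h(0)}[T][\varpi^s]$. One exchange shows that
\begin{equation}\label{deepen}
[K/\OO\varpi^jh]=\chi(h(0))^j\,[h][K/\OO h].
\end{equation}
Define
\[
\eps(I)=e(T),\qquad\eps(I,h)=|h(0)|^{1/2}e(K/\OO h).
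\]
The second weight depends only on $I$ and the submodule $\OO h\subset K$, and vanishes if $\val h(0)$ is odd. Both weights are bounded in terms of $s$. If $X$ is invertible on $A$, then $\eps(I)=\chi(\det X|A)$, and $\eps(I,h)=\eps(I)$ when $h(0)$ is a unit.

\begin{lemma}\label{dictionary}
Let $f,g\in I$ and $L=(I/f)^\vee$, so that $1\in L$ and $g\in L^\vee$. Then $K/\OO f=M_{L^\vee}$ as oriented modules, and
\[
\eps(I,f)=|f(0)|^{1/2}\Phi^{00}_L(1,g),\qquad\eps(I)=\Phi^{10}_L(1,g).
\]
If $g(0)$ is a nonzero square of valuation at least $2r$, then
\[
\eps(I,g)=\chi((-1)^rf(0))^{\ell}\,\Phi_L^{11}(1,g),
\]
where $\ell$ is the length of $\OO g\subset M_{L^\vee}$.
\end{lemma}
\pf The module $R_f/XL^\vee$ has the successive subquotients $T$, $\varpi^s\OO/f(0)\OO$, $XA$ and $A/XA$. The two sides of (\ref{transport}) for $L^\vee\subset R_f$ differ by exchanging the middle two. Since $r\ell(A)+(r-s)(\ell(A)-s)\equiv sr+s(\ell(A)+1)$, we get $[M_{L^\vee}]=\iota^{sr}[T][\varpi^s]$. This proves the first assertion and the formula for $\eps(I,f)$.

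The element $1\in L$ has kernel $T$ on $M_{L^\vee}$, and $[1]^*=\chi(-f(0))^{r-s}[\varpi^s]$. By (\ref{sym}), whenever $bg\in T$,
\begin{equation}\label{phiT}
\Phi_L^{1b}(1,g)=\chi(-(-1)^rf(0))^s\,e(T/\OO bg).
\end{equation}
For $b=0$ only even $s$ contributes, and we get $\eps(I)$.

For the last formula write $K=T\oplus\OO z$ with $z(0)=\varpi^s$, and $g=t+u\varpi^jz$. Here $u$ is a square unit and $j\ge r$. The image of $g$ in $M_{L^\vee}$ is $t$. The element $z$ generates a direct summand of $K/\OO g$ of length $j+\ell$, with quotient $T/\OO t$. In it $\varpi^jz=-u^{-1}t$. Comparing $[t][T/\OO t][z]$ with the canonical orientation gives $\eps(I,g)=\iota^\ell e(T/\OO t)$. If this is nonzero, then $\ell\equiv s\pmod 2$, and (\ref{phiT}) finishes the proof.\qed

\section{Counting self-dual lattices}

Let $f,g\in R$, one of them monic. Consider the rings
\[
\OO[x]/(f(x^2),g(x^2))\qquad\text{and}\qquad\OO[x]/(f(x^2),xg(x^2)).
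\]
When they are finite, let $N_C(f,g)$ and $N_D(f,g)$ be their numbers of ideals $P$ with $\mathrm{Ann}(P)=\bar P$. Put $N_B(f,g)=N_D(g,f)$.

\begin{thm}\label{thm:count}
$\displaystyle N_C(f,g)=\sum_{I\supset(f,g)}\eps(I)\quad$ and $\quad\displaystyle N_D(f,g)=\sum_{I\supset(f,g)}\eps(I,f)$.
\end{thm}

Denote the right hand sides by $N'_C$ and $N'_D$, and put $N'_B(f,g)=N'_D(g,f)$. Both sides depend only on the defining ideal in $\OO[x]$. For $N'_D$ this holds because that ideal determines $(f,g)$ and $(f,Xg)$. By Nakayama's lemma the ideal is unchanged by small perturbations of the coefficients that keep the monic polynomial monic. So we may assume that the monic polynomial is separable with nonzero constant term.

\para{Fourier transforms}\label{FT}
Fix such an $f$. Write $V=F[x]/(\mathsf a(x))$ as in (\ref{lie}). Put $\mathsf b=g(x^2)$ for $B,C$ and $\mathsf b=xg(x^2)$ for $D$. Give $V$ the form $\Tr(\mathsf b\,y\bar z/\mathsf a'(x))$. The order $\OO[x]/(\mathsf a)$ is self-dual for $\Tr(yz/\mathsf a'(x))$. Hence $\LL\mapsto\mathsf b\LL/(\mathsf b)$ shows that
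\begin{equation}\label{Nlattice}
N_G(f,g)=\#\{\text{self-dual lattices }\LL\subset V\text{ with }1\in\LL\}.
\end{equation}

For $C$ and $D$ we regard $N$ and $N'$ as functions of $g\in E^\times$, zero outside $R_f$. We put $\hat N(b)=\int N(g)\psi(\res(bg))\,dg$.

For $B$ they are functions on $F[X]/(Xf)=E\times F$, zero outside $R/(Xf)$, which is given volume $1$. The coefficient of $X^n$ is now $\res_1(b,\beta)=\res(b/X)+\beta/f(0)$, and we put
\[
\hat N(b,\beta)=\int_{g(0)\in F^{\times2}}N(g)\,|g(0)|^{-1/2}\,\psi\big(\res_1((b,\beta)g)\big)\,dg .
\]
The integrals for $N'$ converge absolutely, since the weights are bounded and $\sum_{I\ni f}[R:I]^{-1}<\infty$. For $N$ this will be clear from the next proof.

Let $\gamma(c)$ be the Weil index of $cy^2$. It is $1$ if $\val c$ is even and $\chi(c)\rho$ if $\val c$ is odd.

\begin{prop}\label{FE}
Both $N$ and $N'$ satisfy
\begin{align*}
(D)&&\hat N(b)&=\eta(b)\,|b|^{-1}\,\hat N(-1/b),\\
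(B)&&\hat N(b,\beta)&=\frac{\gamma(\beta/f(0))}{\gamma(1/f(0))}\,\eta(b)\,|b|^{-1}|\beta|^{-1/2}\,\hat N(-1/b,-1/\beta),\\
(C)&&\widehat{\eta N}(b)&=\gamma(1/f(0))\,\eta(b)\,|b|^{-1}|X|^{-1/2}\,\hat N(1/bX).
\end{align*}
\end{prop}
\pf \step1{The function $N$}
The group $V^\times$ acts on pairs $(\LL,g)$, with $\LL$ self-dual for $g$, by $(\LL,g)\mapsto(t^{-1}\LL,t\bar tg)$. There are finitely many orbits. They are open and have compact stabilizers. By (\ref{Nlattice}), the measure defining $\hat N$ is therefore a finite combination of images of Haar measures on self-dual lattices $\LL$ under maps $y\mapsto gy\bar y$.

So $\hat N$ is a combination of mean values $\mathrm G(\LL,Q)$ of $\psi\circ Q$ on $\LL$. Here $Q(y)=\res(bgy\bar y)$, or its analogue with $\res_1$. If $\LL^Q$ is the dual lattice for $Q$, Weil's formula \cite{We} says
\[
\mathrm G(\LL,Q)=\gamma(Q)\,\big(\vol\LL^Q/\vol\LL\big)^{1/2}\,\mathrm G(\LL^Q,-Q).
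\]
Scaling the norm form of a quadratic algebra multiplies its Weil index by the corresponding quadratic character.

For $D$ we have $\LL^Q=b^{-1}\LL$, and $\gamma(Q)=1$ at $b=1$ since $\LL$ is self-dual. This gives $(D)$. For $B$ the line $x=0$ contributes the additional form $\beta g(0)y^2/f(0)$, and we get $(B)$.

For $C$ we have $\LL^Q=(bx)^{-1}\LL$ and $\gamma(Q)=\eta(bg)\gamma_0$. Here $\gamma_0$ is the Weil index of $\res(y_0^2-Xy_1^2)$ on $E^2$. Computing it with the lattice $R_f^2$ gives the normalized Gauss sum of $y^2/f(0)$ on $\OO/f(0)$, which is $\gamma(1/f(0))$. This proves $(C)$.

\step2{The functions $N'_D$ and $N'_C$}
By Lemma \ref{dictionary},
\[
\hat N_D'(b)=|f(0)|^{1/2}\sum_{L\ni1,b}e(M_L)\vol(L)^{-1},\qquad
\hat N'_C(b)=\sum_{L\ni b}\eps_L(1)\vol(L)^{-1}.
\]
In the first sum replace $L$ by $bL$. Since $\hat N'_D$ is even, we obtain $(D)$.

In $N'_C(g)=\sum_L\eps_L(1)1_{L^\vee}(g)$ replace $L$ by $g^{-1}L^\vee$. This gives $\eta(g)N'_C(g)=\sum_{L\ni1}\eps_{L^\vee}(g)$. By Proposition \ref{fourier} and Lemma \ref{orient}(c),
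\[
\widehat{\eta N'_C}(b)=\rho^{r^2}\chi(-f(0))^r|X|^{1/2}\sum_{L\ni1}\eps_L(Xb)\vol(L)^{-1}.
\]
Replace $L$ by $XbL$. As $\rho^{r^2}\chi(-f(0))^r\eta(X)=\gamma(1/f(0))$, we obtain $(C)$.

\step3{The function $N'_B$}
For $\alpha\in\{0,1\}$, $I\ni f$ and $L=(I/f)^\vee$, put
\[
\Theta_L^\alpha(b,\beta)=\int_{I/(Xf)}\eps(I,g)\,\chi(g(0))^\alpha|g(0)|^{-1/2}\,\psi\big(\res_1((b,\beta)g)\big)\,dg .
\]
Then $\hat N'_B=\frac12\sum_L(\Theta_L^0+\Theta_L^1)$. The weight in the integral is invariant under $XI$, so $\Theta^\alpha_L$ vanishes unless $b\in L$.

Take $m$ large with $m+r\equiv\alpha\pmod2$, and put $P=K/\OO\varpi^mf$. By (\ref{deepen}), the weight equals $\eps_P(g)$ for $\val g(0)\le m$. The remaining $g$ contribute $O(q^{-m/2})$ in both integrals. Under $\res_1$ we have
\[
P^*=(M_L\oplus\varpi^{-m}\OO)/\OO(1,1).
\]
By (\ref{deepen}) and Lemma \ref{orient}(c), its dual orientation is $\chi(f(0))^m\chi(-f(0))^r[M_L][\varpi^{-m}]$.

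Let $m'$ be even and much larger than $m$. Orient $Q=M_L\oplus\varpi^{-m}\OO/\varpi^{m'}\OO$ by $[M_L][\varpi^{-m}]$. Put $v_1=(1,1)$ and $v_2=(b,\beta)$. Proposition \ref{fourier} gives
\begin{equation}\label{Theta}
\Theta^\alpha_L(b,\beta)=\iota^rq^{-r/2}\big(\rho\chi(f(0))\big)^\alpha\vol(L)^{-1}\lim_mq^{-m/2}\,\eps_{Q/\OO v_1}(v_2).
\end{equation}

Put $j=\val\beta$ and exchange $v_1,v_2$ by Lemma \ref{two}. We may assume that $Q/(\OO v_1+\OO v_2)$ is even. Then $s_2\equiv\alpha$, $s_1\equiv\ell_0\equiv\alpha+j$ and $\chi(u)=\chi(\beta)$. The exchange contributes $\chi(\beta)^{\alpha+j}\iota^{\alpha(\alpha+j)}$.

Next divide by $(b,\beta)$. This replaces $L,m,m'$ by $b^{-1}L,m+j,m'-j$, and multiplies the orientation by $\eta(b)\chi(\beta)^m$. Making the last truncation even again contributes $\iota^{rj}$. Let $\alpha'\in\{0,1\}$ be congruent to $\alpha+j$. Since $\Theta^{\alpha'}$ has parity $\iota^{\alpha'}$, formula (\ref{Theta}) gives
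\begin{gather*}
\Theta_L^\alpha(b,\beta)=\omega\,\eta(b)|b|^{-1}|\beta|^{-1/2}\,\Theta^{\alpha'}_{b^{-1}L}(-1/b,-1/\beta),\\
\omega=\chi(\beta)^{r+j}\,\iota^{\alpha(\alpha+j)+rj+\alpha'}\big(\rho\chi(f(0))\big)^{\alpha-\alpha'}.
\end{gather*}
For both values of $\alpha$, we find $\omega=\chi(\beta)^r$ when $j$ is even, and $\omega=\chi(\beta)^{r+1}\iota^r\rho\chi(f(0))$ when $j$ is odd. In all cases this is $\gamma(\beta/f(0))/\gamma(1/f(0))$. Summing over $L$ and $\alpha$ proves $(B)$.\qed

\begin{lemma}\label{uncertainty}
Let $\mathcal E\neq0$ be a product of finitely many local fields, and let $\|\cdot\|$ be a product of positive powers of their absolute values. Let $z\in\mathcal E^\times$ be topologically nilpotent. If a bounded continuous function $\phi$ on $\mathcal E$ satisfies
\[
\phi(y+1)=\phi(y),\qquad\phi(y)=\|z\|^{1/2}\|y\|^{-1}\phi(z/y),
\]
then $\phi=0$.
\end{lemma}
\pf Put $u_0=1$, $u_1=y$ and $u_{j+2}=u_{j+1}+zu_j$. In each field, $t^2-t-z$ has one unit root and one topologically nilpotent root. So, if each component of $y$ avoids a countable set, all $u_j$ are invertible and $\|u_j\|$ has a nonzero limit. Iteration gives $\phi(y)=\|z\|^{j/2}\|u_j\|^{-1}\phi(u_{j+1}/u_j)$, which tends to $0$. These $y$ are dense.\qed

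\medskip
\noindent Proof of Theorem \ref{thm:count}: Put $\delta=N-N'$. It is locally constant in $g$, and it satisfies the equations of Proposition \ref{FE}.

\step1{The orthogonal case}
We treat $B$ and $D$ together, by induction on the degree of the monic generator $\mathsf a(x)$. In degree $0$ both sides are $1$. In degree $1$ the ring is $\OO/g(0)$, and both sides are $1$ or $0$ according as $\val g(0)$ is even or odd.

In general reduce $\mathsf b$ modulo $\mathsf a$. If the coefficient of $x^{\deg\mathsf a-1}$ in $\mathsf b$ is a unit, then $\delta=0$ by induction. So $\delta$ is supported where $\res(g)$, respectively $\res_1(g)$, lies in $\varpi\OO$. Hence $\hat\delta$ has period $\varpi^{-1}$. Lemma \ref{uncertainty} applies to $\phi(y)=|\hat\delta(y/\varpi)|$ with $z=-\varpi^2$, and gives $\hat\delta=0$.

For $D$ this means $\delta=0$. For $B$ it means $\delta=0$ when $g(0)$ is a square. Multiplying $g$ by a unit changes neither side, so this covers all even $\val g(0)$. For odd $\val g(0)$ the finite ring has odd length, and both sides vanish.

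\step2{The symplectic case}
We use induction on $r=\val f(0)$, for all monic $f$. If $r=0$, then $x$ is a unit modulo $f(x^2)$, and the assertion is that of Step 1. Both sides are multiplicative when $f$ is split by Hensel's lemma into a factor congruent to $X^n$ and a factor with unit constant term. So we may assume $f\equiv X^n\pmod\varpi$ with $n\ge1$.

If $\val g(0)<r$, then $(f,g)=(g+X^mf,f)$. The first generator is monic for large $m$, so $\delta(g)=0$ by induction. Thus $\delta$ and $\eta\delta$ are supported on $XR_f$, and their transforms have period $X^{-1}$. By $(C)$, used at $b$ and at $1/bX$, Lemma \ref{uncertainty} applies to
\[
\phi(y)=|\hat\delta(y/X)|+|\widehat{\eta\delta}(y/X)|
\]
with $z=X$. Hence $\delta=0$.\qed

\section{Comparison between $\mathfrak{so}_{2n+1}$ and $\mathfrak{sp}_{2n}$}

\begin{lemma}\label{corner}
Let $E=\prod_{i\in\Omega}E_i$ be a product of local fields with uniformizers $\varpi_i$, and let $\Phi\in C_c^\infty(E\times E)$. If $v,v^*\in E^\times$ and all $v_iv_i^*$ are small enough, then
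\[
\sum_{m\in\mathbb Z^\Omega}z^m\Phi(\varpi^mv,\varpi^{-m}v^*)=\sum_{U\subset\Omega}\ \sum_{m\in\mathbb Z^\Omega}z^m\Phi(\varpi^mv_U,\varpi^{-m}v^*_{\Omega\setminus U}).
\]
Here $v_U$ is the projection to the factors in $U$. The left side is a finite sum. Each inner sum on the right is a rational function of $z\in(\mathbb C^\times)^\Omega$, with at most simple poles along the $z_i=1$.
\end{lemma}
\pf By linearity we reduce to one field and $\Phi=\phi\otimes\phi^*$. If $y$ or $y^*$ is small, then $\phi(y)\phi^*(y^*)=\phi(y)\phi^*(0)+\phi(0)\phi^*(y^*)-\phi(0)\phi^*(0)$. The last term sums to the rational function $0$.\qed

\para{Small vectors}
Fix an elliptic Levi datum with $f\in R$. Attach to $G=D,C,B$ the pairs $(a,b)=(0,0),(1,0),(1,1)$. Choose small elements $t_i\in E_i^\times$ for $i\ge1$. Let $\xi_0$ run through small representatives of $E_0^\times$ modulo norms from $F[x]/(f_0(x^2))$. There are $2^{m_0}$ classes, where $m_0$ is the number of factors of $E_0$.

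For $S\subset\{1,\dots,k\}$, write $f$ for $f_0f_S$, and put
\[
g=f'(X)\cdot\big(\xi_0,(x_i^{a+b}t_i)_{i\in S}\big)\in E .
\]
For $B$, also prescribe for $g(0)$ a small nonzero square. Define
\[
\NN_G(f_0;S)=|\Delta_G|^{1/2}\sum_{\xi_0}N_G(f,g).
\]
The exponent $a+b$ makes the pairing of $V_i^+$ with $V_i^-$ equal to $\Tr(t_iyz/2)$ in all three cases. Let $d_i$ be the residue degree of $E_i$, and put $d_S=\prod_{i\in S}d_i$.

\begin{prop}\label{NtoJ}
There is a function $\mathcal G$ with $\mathcal G(\emptyset)=1$, independent of $G$ and $f_0$, such that
\[
d_S\,\NN_G(f_0;S)=\sum_{U\subset S}\mathcal G(U)\,(-1)^{|S\setminus U|}\JJ_G(f_0;S\setminus U).
\]
\end{prop}
\pf Rescale so that the forms are independent of the small parameters. The vector $1$ of (\ref{Nlattice}) becomes a vector with components $v_i^+=1$ and $v_i^-=t_i$, and with a small component in $V_0$. That component lies in every self-dual lattice, since there are finitely many modulo $\Lambda$. We may therefore omit it.

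Let $L$ be a stable lattice in $V_\tau$, for a signed set $\tau$. Define
\[
a_L(\mu)=\sum_{\text{orderings}}e^{\mu\cdot h(L)}/\theta(\mu),\qquad
b_L(\mu)=\prod_id_i\cdot\sum_m1_L(\varpi^mv_\tau)\,e^{-\sum m_id_i\mu_i}.
\]
Here $h(L)$ is the vector of $\log_q$-volumes of the graded pieces, and $\theta$ is as in (\ref{arthur}). In $a_L$ the poles along $\mu_i=\mu_j$ cancel between adjacent orderings. So both functions have only simple poles along the $\mu_i=0$ near the origin. Their residues there are the corresponding functions for $L_{\tau\setminus i}=L\cap V_{\tau\setminus i}$.

Let $A(L)$ and $B(L)$ be the constant terms of their Laurent series, both equal to $1$ for empty $\tau$. Replacing $L$ by $\varpi_i^{-1}L$ multiplies both functions by $e^{d_i\mu_i}$. Hence
\begin{equation}\label{shift}
A(\varpi_i^{-1}L)-A(L)=d_iA(L_{\tau\setminus i}),\qquad B(\varpi_i^{-1}L)-B(L)=d_iB(L_{\tau\setminus i}).
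\end{equation}
Define $\Gamma$ recursively by
\[
B(L)=\sum_{\tau'\subset\tau}\Gamma(L_{\tau'})\,A(L/L_{\tau'}).
\]
Then $\Gamma$ is invariant under each $\varpi_i$. Indeed, by induction and (\ref{shift}), the terms with $\tau'\ne\tau$ change in total by $d_iB(L_{\tau\setminus i})$, and so does the left side.

Now let $L$ be self-dual. By (\ref{arthur}) and Lemma \ref{corner},
\[
(-1)^{|S|}w(L)=\sum_{\sigma\in\{\pm\}^S}A(L_\sigma),\qquad
d_S\,\#\{t\in\Lambda:v\in tL\}=\sum_{\sigma\in\{\pm\}^S}B(L_\sigma).
\]
Insert the definition of $\Gamma$ in the second identity, and apply the first to $L^\tau$. We obtain
\[
d_S\,\#\{t\in\Lambda:v\in tL\}=\sum_\tau\Gamma(L_\tau)\,(-1)^{|S|-|\tau|}\,w(L^\tau),
\]
where $\tau$ runs through the signed subsets of $S$. Both factors on the right are $\Lambda$-invariant. Sum over $L$ modulo $\Lambda$ and over the forms, using (\ref{parab}). The claim follows with
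\[
\mathcal G(U)=\sum_{\tau\in\{\pm\}^U}|\Delta_{\GL(V_\tau)}|^{1/2}\sum_{L\subset V_\tau\bmod\Lambda}\Gamma(L).\eqno\qed
\]

\begin{prop}\label{rankone}
$\NN_C(f_0)*\NN_C(1)=\NN_B(f_0)*\NN_D(1)$.
\end{prop}
\pf \step1{Introducing a parameter}
For any $a,b\in\{0,1\}$ put $v=(1,(x_i^a))$, and let $v^*$ be the linear form $y\mapsto\Tr((\xi_0,(x_i^bt_i))\,y)$. In this proof $\vol$ is a product of fixed Haar measures on the fields. Consider the finite sum
\[
Y^{ab}(\zeta)=|\Delta_C|^{1/2}\sum_{L\subset E}\Phi_L^{ab}(v,v^*)\vol(L)^{-\zeta}.
\]
For $a=b=1$, include in each term the sign $\chi((-1)^rf(0))^{\ell(\OO v^*)}$ of Lemma \ref{dictionary}, with $\OO v^*\subset M_L^*$.

The character $\eta$ is trivial on the $E_i$ with $i\ge1$. So Theorem \ref{thm:count}, Lemma \ref{dictionary} and (\ref{sym}) give $Y^{ab}(0)=|\Delta_G|^{1/2}N_G(f,g)$ for the three pairs attached to $D,C,B$. If $f_0=1$, then $r$ is even and $\eta=1$, so (\ref{sym}) also gives $Y^{01}(0)=Y^{10}(0)$.

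\step2{Factorization}
Group the lattices into orbits under the uniformizers of all fields of $E$. Apply Lemma \ref{corner} to each orbit, with $z_i=\eta(\varpi_i)|\varpi_i|^\zeta$. This writes $Y^{ab}$ as a sum, over the decompositions $E=E'\times E''$, of the meromorphic functions
\[
|\Delta_C|^{1/2}\sum_L\Phi_L^{ab}(v',v''^*)\vol(L)^{-\zeta}.
\]
Here $v'$ and $v''^*$ are the components of $v$ on $E'$ and of $v^*$ on $E''$.

Fix $L'=L\cap E'$ and $L''=L/L'$. The lattices $L$ above them correspond to those $\phi\in\Hom_F(E'',E')/\Hom_\OO(L'',L')$ for which $X\phi-\phi X$ is integral. Their number is $|\mathrm{Res}|^{-1}$, where $\mathrm{Res}$ is the resultant of the two factors of $f$. Also $X\phi-\phi X$ is the off-diagonal block of a presentation of $M_L$. So the class of $M_L$ is equidistributed in $\Ext^1(M_{L''},M_{L'})$.

The module defining $\Phi_L^{ab}(v',v''^*)$ is an extension of $\ker(bv''^*|M_{L''})$ by $M_{L'}/\OO av'$. Its class is also equidistributed, because the induced map on $\Ext^1$ is surjective. By Lemmas \ref{ext} and \ref{orient}(a), the term belonging to $E'\times E''$ is
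\begin{equation}\label{product}
\pm\Big(|\Delta_C'|^{1/2}\sum_{L'}\Phi_{L'}^{a0}(v',0)\vol(L')^{-\zeta}\Big)\Big(|\Delta_C''|^{1/2}\sum_{L''}\Phi_{L''}^{0b}(0,v''^*)\vol(L'')^{-\zeta}\Big).
\end{equation}
The resultant has been absorbed by the discriminants. The extra sign for $a=b=1$ is constant here, since $\ell(\OO v''^*)\equiv r''\pmod 2$ in every nonzero term. The overall sign is $+$ if $E_0\subset E'$, because $X$ is then a square in $E''$.

For $E'=E_0\times\prod_{i\in U}E_i$, call the two factors $Z^a(f_0;U)$ and $\check Z^b(S\setminus U)$. They do not depend on $\xi_0$.

\step3{Summing over $\xi_0$}
Collect the terms (\ref{product}) according to the set $W$ of factors of $E_0$ lying in $E''$. When $\xi_0$ is multiplied by $t$, the part belonging to $W$ is multiplied by $\eta(t_W)|t_W|^\zeta$. These multipliers, for our $2^{m_0}$ representatives and the $2^{m_0}$ sets $W$, form a matrix that is invertible at $\zeta=0$. Since $Y^{ab}$ is entire, each part is holomorphic at $\zeta=0$. Summing over $\xi_0$ at $\zeta=0$ leaves only $W=\emptyset$. Thus $Z^a(f_0)*\check Z^b$ is holomorphic at $0$, and there
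\begin{align*}
\NN_C(f_0)&=2^{m_0}\,Z^1(f_0)*\check Z^0,&\NN_C(1)&=Z^0(1)*\check Z^1,\\
\NN_B(f_0)&=2^{m_0}\,Z^1(f_0)*\check Z^1,&\NN_D(1)&=Z^0(1)*\check Z^0 .
\end{align*}
The convolutions of the two rows agree as meromorphic functions. Evaluate at $\zeta=0$.\qed

\begin{thm}\label{thm:BC}
For every non-archimedean local field with $p\ne2$ and every Levi datum,
\begin{equation}\label{main}
\JJ_C(f_0)*\JJ_C(1)=\JJ_B(f_0)*\JJ_D(1)\qquad\text{and}\qquad\St_B(f_0)=\St_C(f_0).
\end{equation}
\end{thm}
\pf By Lemma \ref{descent} we may assume that the datum is elliptic for the first identity. Its value at $S$ reads $0=0$ unless $f_0f_S\in R$, so we may assume $f\in R$. Multiplying by $d_S$, or by $(-1)^{|S|}$, is an automorphism of the convolution algebra, and $\mathcal G$ is invertible. The first identity therefore follows from Propositions \ref{NtoJ} and \ref{rankone}.

Insert (\ref{defS}) and cancel $\St_D(1)*\St_D(1)$. This leaves $\St_C(f_0)*\St_C(1)=\St_B(f_0)*\St_B(1)$. For $f_0=1$, uniqueness of square roots gives $\St_C(1)=\St_B(1)$. Cancelling this factor gives the general case.\qed

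\medskip
By (\ref{stab}), the second identity in (\ref{main}) is Theorem A.

\section{Comparison for the three twisted series}

\begin{lemma}\label{primary}
Consider an elliptic datum as in (\ref{groups}), with $f\in\OO[u]$. Factor $f$ into the parts congruent to powers of $u-1$ and of $u+1$, and the rest. Accordingly write $f_0=f_0^+f_0^-f_0^\circ$ and $S=S^+\sqcup S^-\sqcup S^\circ$. Then
\[
\JJ_G(f_0;S)=\JJ_{G_+}(f_0^+;S^+)\,\JJ_{G_-}(f_0^-;S^-)\,\JJ^\circ(f_0^\circ;S^\circ).
\]
The first two factors are Lie algebra integrals at $x=(u-1)/(u+1)$ and $x=(u+1)/(u-1)$. The third does not depend on $G$.
\end{lemma}
\pf This is the linear algebra of \cite[chapters 4 and 8]{BWW}, expressed with lattices. Every $u$-stable lattice is the orthogonal sum of its three primary parts. Each block lies in one part. So the polytope, the group $\Lambda$ and the absolute value of the discriminant all factor.

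On the first two parts, $u$ and $x$ generate the same order, and $u$ is an isometry exactly when $x$ is skew. For $\widetilde\PGL$ and $\widetilde\GL$, the symmetric and alternating parts of $h$ are, up to a factor $2$, the forms $h((1\pm u)y,z)$. The one for which $1\pm u$ is a unit determines $h$ and has the same self-dual lattices. This gives the types in the table. On the third part both $1+u$ and $1-u$ are units, so all kinds of forms lead to the same sum.

A self-dual lattice forces a unit discriminant on each part. If there is one line $F_\pm$, the prescribed total discriminant determines that of its part. For $\widetilde\SO$ there are two choices for the pair of unit discriminants, and they cancel the factor $\frac12$.\qed

\begin{thm}\label{thm:twisted}
For every non-archimedean local field with $p\ne2$ and every Levi datum,
\begin{align*}
\JJ_{\widetilde\PGL}(f_0)&=\St_{\Sp}(f_0)*\St_{\SO_\od}(1),\\
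\JJ_{\widetilde\GL}(f_0)&=\St_{\SO_\od}(f_0)*\St_{\SO_\ev}(1),\\
\JJ_{\widetilde\SO}(f_0)&=\St_{\Sp}(f_0)*\St_{\Sp}(1).
\end{align*}
\end{thm}
\pf \step1{Three quadratic identities}
We claim that
\begin{align*}
\JJ_{\widetilde\PGL}(f_0)*\JJ_{\SO_\ev}(1)&=\JJ_\Sp(f_0)*\JJ_{\widetilde\GL}(1),\\
\JJ_{\widetilde\GL}(f_0)*\JJ_{\widetilde\GL}(1)&=\JJ_{\SO_\od}(f_0)*\JJ_{\SO_\ev}(1),\\
\JJ_{\widetilde\SO}(f_0)*\JJ_{\SO_\ev}(1)&=\JJ_\Sp(f_0)*\JJ_\Sp(1).
\end{align*}
By Lemma \ref{descent} we may take the datum elliptic. We may take $f$ integral, since otherwise there are no stable lattices. By Lemma \ref{primary}, each convolution factors over the three primary parts, and the third factors agree. By the last column of the table in (\ref{groups}), the required identity at each of $u=1$ and $u=-1$ is either a tautology or the first identity in (\ref{main}).

\step2{End of the proof}
Take $f_0=1$ in the second identity and extract square roots. This gives $\JJ_{\widetilde\GL}(1)=\St_{\SO_\od}(1)*\St_{\SO_\ev}(1)$. Insert this and (\ref{defS}) in the three identities, and cancel the invertible factors.\qed

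\medskip
The right hand sides are sums over the elliptic twisted endoscopic groups $\Sp\times\SO_\od$, $\SO_\od\times\SO_\ev$ and $\Sp\times\Sp$ obtained by distributing the linear blocks between two factors. Theorem \ref{thm:twisted} is Theorem B, with the measures and coefficients fixed in (\ref{lie})--(\ref{stab}).

\begin{cor}
Conjecture $(BC_n)$ holds for all $n$ over every non-archimedean local field with $p\ne2$. So do the three fundamental lemmas of \cite{BWW} for strongly regular elements, including the vanishing statement in their Theorem 8.8(b).
\end{cor}
\pf For topologically unipotent elements, the Cayley transform turns $(BC_n)$ into (\ref{main}) with $k=0$. The fundamental lemmas are Theorem \ref{thm:twisted} with $k=0$; the discriminants on their two sides are equal. If $f$ belongs to no element of the non-neutral component of the split group $\mathrm O_{2n+2}(F)$, then no form admits a self-dual lattice. In that case $\JJ_{\widetilde\SO}=0$, hence $\JJ_\Sp=0$.\qed

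\para{The case $p=2$}\label{p=2}
Let $p=2$ and consider
\[
u=\begin{pmatrix}0&-\varpi\\1&\varpi\end{pmatrix}\in\PGL_2(F)=\SO_3(F),\qquad
v=\begin{pmatrix}0&-1\\1&\varpi-2\end{pmatrix}\in\Sp_2(\OO).
\]
Since $\Tr(u)^2/\det u=\varpi=\Tr(v)+2$, these regular elements match. Both are topologically unipotent, because $v$ and $\varpi^{-1}u^2$ have characteristic polynomials congruent to $(t-1)^2$. The stable orbital integral of $v$ is positive. That of $u$ is zero, since $\Tr^2/\det$ never has odd valuation on $\PGL_2(\OO)$. Thus $(BC_1)$, in the form \cite[5.3]{BWW}, fails over every local field of residue characteristic $2$. The Lie algebra identity fails as well: $f=X-\varpi$ occurs in $\mathfrak{sl}_2(\OO)$, whereas in $\mathfrak{pgl}_2(\OO)$ the root of $f$ is always a square modulo $4$.

\end{document}
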